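\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\II}{\mathrm{II}}

\begin{document}
\title{Finsler spaces with parallel curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Clifford-Wolf homogeneous Finsler spaces need not be symmetric, but their curvature is parallel along geodesics. In this paper, we extend Cartan's theorem on parallel curvature to closed Finsler spaces and to homogeneous Finsler spaces, reversible or not. Unless the flag curvature is everywhere positive, the curvature is parallel if and only if the universal cover is obtained from a Riemannian symmetric space by a navigation process whose Killing wind may depend on the direction of travel. In the positively curved case, the universal cover has the curvature eigenvalues and the cohomology ring of a compact rank one symmetric space.

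\textbf{Mathematics Subject Classification (2020)}: 53C60, 53C35, 53C24.

\textbf{Key words}: Finsler spaces, parallel curvature, symmetric spaces, navigation, Clifford-Wolf translations.
\end{abstract}

\section{Introduction}

In this paper we study the Finsler spaces whose curvature is parallel along geodesics. Our goal is to determine them in the closed case and in the homogeneous case. Recall that, by a theorem of \'E. Cartan, a complete simply connected Riemannian manifold has this property exactly when it is a symmetric space.

The problem arises naturally from Clifford-Wolf translations, the isometries of constant displacement. V. N. Berestovskii and Yu. G. Nikonorov \cite{BN} proved that Clifford-Wolf homogeneous Riemannian manifolds are locally symmetric. S. Deng and M. Xu \cite{DX} discovered that this fails for Randers metrics on spheres; see also \cite{XD1,XD2}. Their examples are not Berwald spaces, whereas a Finsler space with isometric geodesic symmetries must be one \cite{MT}. Nevertheless, all these examples have parallel curvature (Proposition \ref{cw} below). One would therefore like to know how far a Finsler space with parallel curvature can be from a symmetric space.

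This class of spaces was considered by P. Foulon \cite{Fo}, who proved that its closed reversible members of negative curvature are Riemannian. The case of constant nonpositive curvature goes back to H. Akbar-Zadeh \cite{AZ}. Foulon and V. S. Matveev \cite{FM} showed that the class is preserved by Zermelo navigation along a Killing field; for homothetic fields see \cite{XMYZ}. We know of no earlier structure theorem for the class as a whole.

Our main result, Theorem \ref{main}, applies to the universal cover of any closed or homogeneous Finsler space with parallel curvature. If the flag curvature is not everywhere positive, the cover is diffeomorphic to a Riemannian symmetric space, and we determine the metric. When there is no Euclidean factor, it is given by
\[
F\bigl(u+W_{X(u)}\bigr)=f(X(u)).
\]
Here $X(u)$ is the point of the Weyl chamber conjugate to the tangent vector $u$, and $W_X$ is a family of Killing fields, each commuting with its derivatives in $X$. Conversely, every Finsler metric of this form has parallel curvature. If the flag curvature is positive, the eigenvalues of the curvature are those of a compact rank one symmetric space. The cover is then homeomorphic to that space, except that for $\mathbb{H}P^m$, $m\geq3$, we obtain only its integral cohomology ring. We do not classify the positively curved metrics up to isometry. They include all the metrics of constant curvature $1$, such as those of R. Bryant \cite{Br}.

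No Riemannian metric and no symmetry is given in advance, so both have to be produced. Following Akbar-Zadeh's idea of using bounded solutions of differential equations along geodesics, we first show that the image of the curvature operator foliates an open part of each tangent space by mutually parallel submanifolds. The smoothness of $F$ at the vectors where these leaves collapse then forces them to be isoparametric for a Euclidean metric. These Euclidean metrics form the symmetric metric, and the centers of the leaves form the wind.

\section{Preliminary}

Let $(M,F)$ be a connected Finsler space of dimension $n\geq2$. Thus $F$ is positively homogeneous, and smooth and strongly convex on $TM\backslash0$. Tensors are allowed to depend on $y\in TM\backslash0$. We write $g=g_y$ for the fundamental tensor and $R=R_y$ for the Riemann curvature. The operator $R_y$ is $g_y$-self-adjoint and $R_yy=0$.

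Let $D_a$ be the ordinary derivative in the variable $y$ in the direction $a$, let $\nabla_a$ be the horizontal derivative of the Berwald connection, and put $T'=\nabla_yT$. Then $g'=0$, the function $F$ is constant along horizontal curves, and the Jacobi equation is $J''+RJ=0$. We refer to \cite{BCS,Sh} for this calculus.

\begin{definition}
The space $(M,F)$ has parallel curvature if $R'=0$. Its rank is $r=\min_y\dim\ker R_y$. It is cocompact if $M$ is covered by the images of a compact set under isometries.
\end{definition}

Closed spaces, homogeneous spaces and their universal covers are cocompact. A cocompact space is complete in both directions, and any smooth tensor constructed from $F$ is bounded on its unit vectors.

Put
\[
P(a,b)=(D_aR)b,\qquad \Theta_ab=\tfrac13\bigl(P(a,b)+2P(b,a)\bigr).
\]
Thus $\Theta_a$ is the horizontal curvature of the Berwald connection evaluated on $(a,y)$. If $T'=0$ and $a$ is parallel along a geodesic, the Ricci identities contracted with $y$ read
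\begin{equation}\label{ricci}
\nabla_aT=-(D_aT)',\qquad (D_aT)''+D_{Ra}T=\Theta_a\cdot T,
\end{equation}
where $\Theta_a$ acts as a derivation. The curvature of the horizontal distribution is $\Omega(a,b)=\frac13(P(b,a)-P(a,b))$. Its Bianchi identity gives $\Omega'(a,b)+(\nabla_aR)b-(\nabla_bR)a=0$. When $R'=0$, this and \eqref{ricci} yield
\begin{equation}\label{bianchi}
\Omega'=0 .
\end{equation}

A homogeneous Finsler space is restrictively Clifford-Wolf homogeneous exactly when each tangent vector extends to a Killing field of constant length; see \cite{XD2}. So these spaces are covered by the following proposition.

\begin{proposition}\label{cw}
If every tangent vector extends to a Killing field of constant length, then the curvature is parallel.
\end{proposition}

\begin{proof}
The integral curves of such a field $Y\neq0$ are geodesics. The fields invariant under its flow are therefore Jacobi fields, and they have constant $g_Y$-products. They satisfy $J'=SJ$ with $S$ skew-adjoint, so $S'+S^2+R=0$. Separating the skew and symmetric parts gives $S'=0$ and $R=-S^2$.
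\end{proof}

\begin{lemma}\label{two}
Let $e$ be a field along a geodesic and $\kappa\in\R$. If $\phi e$ is a Jacobi field for every solution of $\phi''+\kappa\phi=0$, then $e'=0$ and $Re=\kappa e$.
\end{lemma}

\begin{proof}
We have $\phi(e''+Re-\kappa e)+2\phi'e'=0$, where $\phi$ and $\phi'$ are arbitrary at any given time.
\end{proof}

We also need the basic theory of isoparametric submanifolds \cite{Te,PT}. A submanifold of a Euclidean space $\cV$ is isoparametric if its normal bundle is flat and its principal curvatures along parallel normal fields are constant. Let $B$ be a compact connected one, contained in no affine hyperplane. Its parallel normal fields form a vector space $\fa$ of maps $B\to\cV$. Those which are not immersions form the mirrors of a finite reflection group. Let $C$ be an open chamber. Then:
\begin{itemize}
\item Each $u\in\cV$ lies on $Z(B)$ for a unique $Z=X(u)\in\overline C$, and $X$ is Lipschitz.
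\item The map $(b,Z)\mapsto Z(b)$ is a diffeomorphism from $B\times C$ onto the set of regular vectors. The other vectors form a finite union of submanifolds of codimension at least two.
\item For $Z\in C$, the maximum of $\langle u,\cdot\rangle$ on $Z(B)$ is $\langle X(u),Z\rangle$.
\end{itemize}

\section{Navigation metrics on symmetric spaces}

Let $M_1$ be a simply connected Riemannian symmetric space without Euclidean factor, possibly a point. Fix an open Weyl chamber $C$ in a Cartan subspace $\fa$. Each $u\in TM_1$ is conjugate under the connected isometry group to a unique $X(u)\in\overline C$, and $u$ is regular if $X(u)\in C$. Let $M=M_1\times\R^k$. We call the submanifolds $M_1\times\{z\}$ slices.

\begin{definition}
A wind is a smooth family of vector fields $W_s$ on $M$, positively homogeneous of degree one in $s=(X,v)\in C\times\R^k$, such that

(1) $W_s-v$ is tangent to the slices and is a Killing field on each of them;

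(2) $W_s$ commutes with its first partial derivatives with respect to $s$.

\noindent A Finsler metric $F$ on $M$ is a navigation metric if there are a wind and a function $f$ such that
\[
\Psi(u,v)=u+W_{(X(u),v)}
\]
maps the pairs $(u,v)$ with $u$ regular diffeomorphically onto a dense open subset of $TM$, and $F(\Psi(u,v))=f(X(u),v)$.
\end{definition}

If $M_1$ is a point, these are the Minkowski norms. If $W_s=v$, they are the invariant Berwald metrics of Z. I. Szab\'o \cite{Sz}.

\begin{proposition}\label{converse}
Every navigation metric has parallel curvature. Its geodesic with initial vector $\Psi(u,v)$ is $t\mapsto\exp(tW_s)\gamma_u(t)$, where $s=(X(u),v)$ and $\gamma_u$ is the geodesic of the slice with initial vector $u$.
\end{proposition}

\begin{proof}
For a covector $p$, let $\mu(p)\in\overline C$ be the value of $X$ on the vector dual to $p|_{TM_1}$, and put $\mu_Z=\langle Z,\mu\rangle$. We regard vector fields as linear functions on $T^*M$. Let $N_s=\{u+W_s:X(u)=X\}$. The support function of the fibers of $N_s$ is $H_s=\mu_X+W_s$.

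The Hamiltonian $H=\frac12F^{*2}$ satisfies $H\geq H_s-\frac12f(s)^2$, with equality on the Legendre image $N_s^*$ of $N_s$. A covector of $N_s^*$ has a nondegenerate maximum on the fiber of $N_s$, so it is regular. Hence $H$ and $H_s$ have the same Hamiltonian vector field on $N_s^*$. Among the regular covectors, $N_s^*$ is defined by $\partial_sH_s=\frac12\partial_sf^2$. The functions $\mu_Z$ Poisson commute with each other and with the wind, so condition (2) gives $\{H_s,\partial_sH_s\}=0$. The flow of $H_s$ therefore preserves $N_s^*$. It is the composition of the flows of $\mu_X$ and $W_s$, which proves the formula for geodesics.

Let $e$ be a parallel eigenvector field along $\gamma_u$ with Riemannian curvature $\kappa\neq0$. The Jacobi fields $\phi e$ come from variations with $X$ fixed. By Lemma \ref{two}, $\exp(tW_s)_*e$ is a parallel eigenvector field of $R$ with eigenvalue $\kappa$.

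Next let $\dot W$ be the derivative of $W_s$ in a direction $(Z,w)$, and regard $Z$ as a parallel field on the flat containing $\gamma_u$. Put $\zeta=\exp(tW_s)_*Z+\dot W$. Translating $\gamma_u$ in its flat by $\epsilon Z$ and applying $\exp(\epsilon\dot W)$ shows that $\zeta$ is a Jacobi field. Varying $s$ shows that $t\zeta$ is one as well. So $\zeta'=0$ and $R\zeta=0$. We have found a parallel eigenframe with constant eigenvalues along a dense set of geodesics.
\end{proof}

For example, let $M=M_1$ be compact, let $K$ be a Killing field, and let $\chi$ be a smooth invariant function on $TM\backslash0$, homogeneous of degree one. For small $\epsilon$, the equation
\[
F\bigl(u+\epsilon\chi(u)K\bigr)=|u|
\]
defines a navigation metric. For $\chi=|u|$ this is the usual Zermelo navigation \cite{BRS,FM}, and the Hopf field gives Clifford-Wolf homogeneous Randers spheres as in \cite{DX}. On $SU(3)$ we may take the odd function $\chi(u)=\sqrt{-1}\,\mathrm{tr}(u^3)/|u|^2$. For $K\neq0$ and small $\epsilon\neq0$, the metric is then reversible and not Riemannian. Since $\mathrm{tr}\,R$ is a positive constant multiple of $F^2$, it is not even a Berwald metric.

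We can now state our main result.

\begin{theorem}\label{main}
Let $(M,F)$ be a simply connected cocompact Finsler space with parallel curvature.

(1) If the flag curvature is not everywhere positive, then $(M,F)$ is isometric to a symmetric space $M_1\times\R^k$ endowed with a navigation metric.

(2) If the flag curvature is everywhere positive, then after scaling one of the following holds.

\quad(a) The flag curvature is $1$, and $M$ is homeomorphic to $S^n$.

\quad(b) For every unit vector $y$, the nonzero eigenvalues of $R_y$ are $1$ and $4$, with the same multiplicities as on one of the spaces $\mathbb{C}P^m$, $\mathbb{H}P^m$ $(m\geq2)$, $\mathbb{O}P^2$. The manifold $M$ has the integral cohomology ring of that space. It is homeomorphic to it, except possibly in the case of $\mathbb{H}P^m$ with $m\geq3$.
\end{theorem}

In the rest of the paper, $(M,F)$ satisfies the hypotheses of this theorem.

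\section{The eigenspaces of the curvature}

Put $E=\mathrm{Im}\,R$ and $E_0=\ker R$. Let $\mathcal{O}\subset TM\backslash0$ be the set where the number of distinct eigenvalues of $R$ is locally constant. It is open, dense and invariant under the geodesic flow. On $\mathcal{O}$ the eigenvalues and eigenspaces are smooth.

\begin{lemma}\label{local}
Let $a,b$ be local eigenvector fields of $R$ on $\mathcal{O}$, with eigenvalues $\lambda_a,\lambda_b$.

(1) We have $\nabla_a\lambda_b=0$. If $\lambda_a\neq0$, then $D_a\lambda_b=0$.

(2) If $\lambda_a\lambda_b\neq0$, the $E_0$-component $\II(a,b)$ of $D_ab$ is symmetric in $a,b$, and vanishes when $\lambda_a\neq\lambda_b$. Moreover $\II'=0$.

(3) If $\lambda_a=\lambda_b=0$, then $D_ab-D_ba\in E_0$.

(4) If $\lambda_a=0\neq\lambda_b$, then $D_ab$ lies in the eigenspace of $b$, and the $E$-component of $D_ba$ is $(D_a\lambda_b/2\lambda_b)\,b$.
\end{lemma}

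\begin{proof}
Take a third eigenvector field $c$, and put
\[
\varphi=g(P(a,b),c)=(D_a\lambda_b)g(b,c)+(\lambda_b-\lambda_c)g(D_ab,c),\qquad \psi=g(P(b,a),c).
\]
These expressions are tensorial, so we may take $a,b,c$ parallel along a given geodesic. Then $\varphi$ and $\psi$ are bounded functions on $\R$, and $\delta=\psi-\varphi$ is constant by \eqref{bianchi}. Formula \eqref{ricci} for $T=R$ gives
\begin{equation}\label{ode}
\varphi''+\lambda_a\varphi=\tfrac13(\lambda_b-\lambda_c)(\varphi+2\psi),\qquad
\psi''+\lambda_b\psi=\tfrac13(\lambda_a-\lambda_c)(\psi+2\varphi).
\end{equation}
Subtracting, we get
\begin{equation}\label{diff}
6(\lambda_a-\lambda_b)\varphi=(5\lambda_b-\lambda_a-\lambda_c)\delta .
\end{equation}

Suppose first that $\lambda_a\neq\lambda_b$. Then $\varphi$ and $\psi$ are constant, and \eqref{ode} is a linear algebraic system. If $\lambda_a=0$, it gives $\psi=-\varphi/2$ when $\lambda_c=\lambda_b$, and $\varphi=\psi=0$ otherwise. This proves (4). If $\lambda_a\neq0$ and $c=b$, it gives $D_a\lambda_b=0$. If $\lambda_c=0$, its determinant is $-\frac13(\lambda_a-\lambda_b)^2$, so $\varphi=\psi=0$.

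Suppose next that $\lambda_a=\lambda_b$. Then
\begin{equation}\label{equal}
(4\lambda_a-\lambda_c)\delta=0,\qquad \varphi''+\lambda_c\varphi=\tfrac23(\lambda_a-\lambda_c)\delta .
\end{equation}
If $\lambda_a=0\neq\lambda_c$, we get $\delta=0$, which is (3). If $\lambda_a\neq0=\lambda_c$, we get $\delta=0$ and $\varphi''=0$. Then $\varphi$ is constant, and (2) is proved.

Finally let $a=b=c$ be a unit field with $\lambda_a\neq0$. Then $\varphi=D_a\lambda_a$ satisfies $\varphi''+\lambda_a\varphi=0$. If $\lambda_a<0$, boundedness gives $\varphi=0$. If $\lambda_a>0$, apply \eqref{ricci} to $T=g$. The bounded function $\theta=(D_ag)(a,a)$ satisfies the resonant equation $\theta''+\lambda_a\theta=-2\varphi$, so again $\varphi=0$. Thus $D_a\lambda_b$ vanishes whenever $\lambda_a\neq0$, and it is constant along the geodesic in all cases. By \eqref{ricci}, $\nabla_a\lambda_b=0$.
\end{proof}

By continuity, the characteristic polynomial of $R$ is constant along every horizontal curve in $TM\backslash0$.

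\section{The geometry of a tangent space}\label{fiber}

In this section and the next we assume $2\leq r<n$. Let $U\subset TM\backslash0$ be the open set where $\dim E_0=r$. In each tangent space, $E$ and $E_0$ define complementary foliations of $U$. By a \emph{leaf} we mean a leaf of $E$, and a path tangent to $E_0$ is called \emph{flat}. Both $F$ and the spectrum of $R$ are constant on leaves. The subspace $E$ is constant along flat paths.

A section $\zeta$ of $E_0$ along a leaf is called \emph{basic} if it is parallel for the Bott connection. By Lemma \ref{local}(4) and continuity, it then satisfies
\begin{equation}\label{basic}
D_e\zeta=\tfrac12R^{-1}(D_\zeta R)e,\qquad e\in E.
\end{equation}

The operators $R$ and $D_\zeta R$, $\zeta\in E_0$, are self-adjoint on $E$ and commute there. Indeed, on $\mathcal{O}$ they are scalar on each eigenspace of $R$. Let $U'\subset U$ be the open set where they have the largest number $m$ of joint eigenspaces in $E$. Since $\mathcal{O}$ is dense, $m$ is also the largest number of distinct nonzero eigenvalues of $R$ on $U$. The open set $U''\subset U'\cap\mathcal{O}$ where $R$ has $m$ of them meets every tangent space, by horizontal transport.

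On $U'$ the joint eigenspaces $E_i$ and the eigenvalues $\lambda_i$ of $R$ on them are locally smooth, and Lemma \ref{local}(1) and (4) hold for them by continuity. In particular, $E_i$ is constant along flat paths in $U'$. The joint eigenvalues $\lambda_i$ and $D_\zeta\lambda_i$, with $\zeta$ basic, are constant along leaves. So $U'$ is a union of leaves.

For the rest of this section we work inside one tangent space $V=T_xM$.

\begin{lemma}\label{transport}
Let $\sigma$ be a path in a leaf, and let $y_t$, $0\leq t\leq1$, be a flat path with $y_0=\sigma(0)$. Then $\sigma$ has a unique deformation $\sigma_t$ through paths in leaves such that $\sigma_t(0)=y_t$ and each point moves along a flat path.
\end{lemma}

\begin{proof}
For small $t$ this follows from the local product structure. By \eqref{basic}, the velocity $e_t$ of $\sigma_t$ satisfies $\partial_te_t=\frac12R^{-1}(\partial_tR)e_t$ in the fixed space $E$. As $R$ commutes with $\partial_tR$,
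\begin{equation}\label{stretch}
e_t=|R_{\sigma_t}|^{1/2}\,|R_\sigma|^{-1/2}e_0 .
\end{equation}
Along $\sigma_t$ the spectrum and $F$ are those at $y_t$. So these paths stay in a compact subset of $U$ and have bounded speed. The basic field $\partial_t\sigma_t$ solves a linear equation along $\sigma_t$ with bounded coefficients, so it is bounded too. Hence the deformation continues up to $t=1$.
\end{proof}

Fix a leaf $B\subset U''$ and a point $b_0\in B$. By the lemma, a flat path $y_t$ starting at $b_0$ yields maps $\iota_t$ from the universal cover of $B$ onto the leaves through $y_t$. As long as the path stays in $U'$, formula \eqref{stretch} says that
\begin{equation}\label{scale}
d\iota_t=\sqrt{\lambda_i(y_t)/\lambda_i(b_0)}\;\mathrm{id}\quad\text{on }E_i .
\end{equation}

\begin{lemma}
The leaf $B$ is a compact embedded submanifold.
\end{lemma}

\begin{proof}
Its closure is a compact subset of $U''$. Suppose that two plaques of a product chart in $U''$ belong to $B$, and join them by a flat path in the chart. The eigenvalues remain distinct along this path and have the same values at both ends. By \eqref{scale}, transport along it is a nonzero translation taking $B$ into itself. This is impossible for a bounded set. So $B$ meets each such chart in at most one plaque.
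\end{proof}

Let $\varepsilon_i$ be the sign of $\lambda_i$ on $B$. Denote by $\cA$ the vector space of maps $\zeta:B\to V$ for which there are constants $\alpha_i(\zeta)$ with
\[
d\zeta=\alpha_i(\zeta)\,|\lambda_i(b_0)|^{-1/2}\,\mathrm{id}\quad\text{on }E_i,\qquad i=1,\ldots,m.
\]
It contains the inclusion of $B$. The common kernel of the $\alpha_i$ is the space $V$ of constant maps, so $\cA$ is finite dimensional. Each $\zeta\in\cA$ has constant rank. Hence the components of its fibers are compact manifolds, along which the image of $d\zeta$ is constant.

Call an $r$-dimensional subspace $A\subset\cA$ \emph{transversal} if $A(b)\oplus E(b)=V$ for all $b\in B$. The next lemma is proved in the appendix.

\begin{lemma}\label{onto}
If $A$ is transversal, then $A+V=\cA$.
\end{lemma}

Let $\Sigma$ be the maximal integral manifold of $E_0$ in $U$ through $b_0$.

\begin{lemma}\label{family}
Transport to $y\in\Sigma$ gives a map $\iota_y\in\cA$ with $\iota_y(b_0)=y$ and all $\alpha_i(\iota_y)>0$, and
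\begin{equation}\label{spectrum}
R_{\iota_y(b)}=\varepsilon_i\,\alpha_i(\iota_y)^2\quad\text{on }E_i(b).
\end{equation}
The leaves $\iota_y(B)$ fill a component $U_0$ of $U\cap V$, and $U_0\subset U'$. The basic fields along $\iota_y$ form a transversal subspace $A_y$. Every limit of the subspaces $A_y$ is transversal.
\end{lemma}

\begin{proof}
First let the flat path stay in $U'$. The one-form \eqref{scale} is defined on $B$, and its periods vanish because $\iota_t$ is bounded. So $\iota_t\in\cA$. It satisfies \eqref{spectrum}, which shows that it depends only on $y_t$. The derivatives of $y\mapsto\iota_y$ are the basic fields, so these belong to $\cA$.

Suppose the path leaves $U'$ for the first time at $y$. The above statements persist at $y$ by continuity, and $D_\zeta R=2\varepsilon_i\alpha_i(\iota_y)\alpha_i(\zeta)$ on $E_i$ for $\zeta\in A_y$. Since $y\notin U'$, there are $i\neq j$ with $\varepsilon_i=\varepsilon_j$ and $\alpha_i=\alpha_j$ on $A_y$. By Lemma \ref{onto}, $\alpha_i=\alpha_j$ on $\cA$. This contradicts $\lambda_i\neq\lambda_j$ on $B$. Thus $\Sigma\subset U'$. The union $U_0$ is connected, and is saturated for both foliations by Lemma \ref{transport}. So it is a component.

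For $\zeta\in A_y$, the image of $d\zeta$ is orthogonal to $\zeta$, so
\[
d\bigl(g_{\iota_y}(\zeta,\zeta)\bigr)=(D_{d\iota_y}g)(\zeta,\zeta).
\]
Here $Dg=O(1/F(y))$, and $d\iota_y=O(F(y))$ by \eqref{spectrum}. Hence the lengths of $\zeta$ at any two points of $B$ have a ratio bounded independently of $y$. Also $A_y(b)$ is $g_{\iota_y(b)}$-orthogonal to $E(b)$, and these inner products range in a compact set. Both properties pass to limits and give transversality.
\end{proof}

Let $C\subset\cA/V$ be the cone where all $\alpha_i>0$. By Lemmas \ref{onto} and \ref{family}, the projections $A_y\to\cA/V$ have uniformly bounded right inverses. By \eqref{spectrum}, a limit of points of $\Sigma$ lies in $U$ as long as the corresponding limit in $\cA/V$ lies in $C$. Hence every path of bounded speed in $C$ lifts, under $y\mapsto\iota_y+V$, to a path of bounded speed in $\Sigma$.

The next lemma is the key step. It uses the smoothness of $F$ on the boundary of $U_0$.

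\begin{lemma}\label{wall}
Let $\alpha$ be one of the $\alpha_i$ which defines a wall of $C$. Let $E^\alpha$ be the sum of the $E_j$ with $\alpha_j$ proportional to $\alpha$. Then there is $\zeta^\alpha\in\cA$, with $\alpha(\zeta^\alpha)=1$, which maps each integral manifold $L\subset B$ of $E^\alpha$ diffeomorphically onto an ellipsoid, centered at $0$, in a subspace $\Pi_L$ of dimension $\dim L+1$.
\end{lemma}

\begin{proof}
We first find a sequence $y_j\in\Sigma$ such that $\iota_{y_j}$ converges to some $\iota\neq0$ lying over an interior point of the wall. If $\dim C\geq2$, lift a segment ending at such a point. If $\dim C=1$, we need a sequence with $F(y_j)=1$ and $\alpha(\iota_{y_j})\to0$. If there is none, $U_0$ is closed in $V\backslash0$, and so equals $V\backslash0$. Each $\iota_y$ is now the unique positive homothety or translation taking $B$ onto its leaf. So $\iota_y(b)\mapsto b$ retracts $V\backslash0$ onto $B$. This is impossible for a closed manifold of dimension $n-r$, with $0<n-r<n-1$.

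Passing to a subsequence, let $A_{y_j}$ converge to $A$. Since $F\circ\iota$ is a positive constant, the subspaces $A(b),E_1(b),\ldots,E_m(b)$ are mutually $g_{\iota(b)}$-orthogonal. The manifolds $L$ are the components of the fibers of $\iota$. Along $L$, the inner product $g_\iota$, the space $T=\mathrm{Im}\,d\iota$ and the fields of $A_0=A\cap\ker\alpha$ are all constant. Let $\Pi_L$ be the orthogonal complement of $T\oplus A_0(b)$. It contains $E^\alpha(b)$ for every $b\in L$, and has dimension $\dim L+1$.

There is a unique $\zeta_L\in A$ with $\alpha(\zeta_L)=1$ whose value at one point of $L$ lies in $\Pi_L$. Its derivative along $L$ lies in $\Pi_L$ and is orthogonal to $\zeta_L$. So $\zeta_L$ maps $L$ into a $g_\iota$-sphere of $\Pi_L$ centered at $0$. On $L$ it agrees with the inclusion up to scaling and translation, so it is a diffeomorphism onto this sphere.

It remains to show that $\zeta_L$ does not depend on $L$. For $\eta\in A_0$, differentiate the identity $g_\iota(\zeta_L,\eta)=0$ at $b\in L$, along a vector which $d\iota$ maps to $e\in T$. We obtain
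\[
(D_eg)\bigl(\zeta_L(b),\eta(b)\bigr)+g\bigl(\dot\zeta(b),\eta(b)\bigr)=0 ,
\]
where the derivative $\dot\zeta\in A_0$ of $\zeta_L$ depends only on $L$ and $e$. As $b$ runs over $L$, the second term is constant. The first is a linear function of the point $\zeta_L(b)$ of a centered sphere. Hence both vanish, and $\dot\zeta=0$.
\end{proof}

The field $\zeta^\alpha$ is unique, and the proof shows that it belongs to every limit $A$ obtained as above.

The antipodal maps of the ellipsoids define a diffeomorphism $s_\alpha$ of $B$. Since $\zeta-\alpha(\zeta)\zeta^\alpha$ is constant on each $L$,
\[
\zeta\circ s_\alpha=\zeta-2\alpha(\zeta)\zeta^\alpha,\qquad\zeta\in\cA .
\]
Let $\Gamma$ be the group generated by the $s_\alpha$. It preserves the supremum norm of $\cA$, so it preserves an inner product. Identify $\cA/V$ with the orthogonal complement $\fa$ of $V$, which is the span of the $\zeta^\alpha$.

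The hyperplanes $\ker\alpha_i$ consist of the maps which are not immersions, so $\Gamma$ permutes them. Their normals span $\fa$, so $\Gamma$ is finite. As it contains the reflections in all walls of $C$, it is transitive on the chambers. Every hyperplane $\ker\alpha_i$ is thus conjugate to a wall, and Lemma \ref{wall} holds for every $\alpha=\alpha_i$, with $\zeta^\alpha\in\fa$ normal to $\ker\alpha$. Note also that $E(wb)=E(b)$ for $w\in\Gamma$.

\begin{lemma}\label{isop}
The sum $\cV=\fa(b)\oplus E(b)$ is direct and independent of $b$. There is an inner product $G$ on $\cV$ for which a translate of $B$ is isoparametric, and $\fa$ is isometrically its space of parallel normal fields.
\end{lemma}

\begin{proof}
The covector $p=g_b(b,\cdot)$ annihilates $E(b)$, and has a strict maximum on $B$ at $b$. Comparing $b$ with $s_\alpha b$ gives $p(\zeta^\alpha(b))>0$ for every $\alpha$. So the functional $Z\mapsto p(Z(b))$ on $\fa$ is represented by a vector of $C$. Using the points $wb$, we obtain such a functional in each open chamber, coming from a covector which annihilates $E(b)$. A nonzero $Z\in\fa$ has positive inner product with every vector of an open chamber whose closure contains $Z$. Hence $Z(b)\notin E(b)$.

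Along an integral manifold $L$ of $E^\alpha$ we have
\begin{equation}\label{three}
\fa(b)\oplus E(b)=(\fa\cap\ker\alpha)(b)\oplus\Pi_L\oplus T,
\end{equation}
where $T$ is the sum of the other spaces $E^\beta(b)$. The three summands are constant along $L$. Since the $E^\alpha$ span $TB$, the space $\cV$ is constant.

Define $G_b$ by making $\fa(b)$ and the distinct $E^\alpha(b)$ orthogonal. On $\fa(b)$ take the inner product of $\fa$. On $E^\alpha(b)$ take the inner product of $\Pi_L$ for which $\zeta^\alpha(L)$ is the sphere of radius $|\zeta^\alpha|$. Then \eqref{three} is $G_b$-orthogonal, and $G_b$ is constant along $L$ on the first two summands.

For the third, choose $Z\in\fa\cap\ker\alpha$ on no other mirror. The image under $Z$ of a neighborhood of $L$ is a submanifold with tangent space $T$ at the point $Z(L)$. The conormal vector $G_b(Z(b),\cdot)$ is independent of $b\in L$, and hence so is the second fundamental form in its direction. By Lemma \ref{local}(2), the distinct $E^\beta(b)$ are orthogonal for this form. The map $Z$ sends the integral manifold of $E^\beta$ through $b$ to a $G_b$-round sphere with radius vector $\nu=\beta(Z)\zeta^\beta(b)$, and $G_b(Z(b),\nu)=G_b(\nu,\nu)$. So the form equals $-G_b|_T$.

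Thus $G=G_b$ is constant on $B$. The fields of $\fa$ are normal, and their derivatives are tangent with constant eigenvalues. This proves the lemma.
\end{proof}

We note that \emph{every $q\in\cV$ belongs to some $E(b)$}. Indeed, choose $b$ so that the normal component of $q$ is shortest. Moving along $E^\alpha$, we can make its $\zeta^\alpha$-component zero without changing the orthogonal ones. So at $b$ all these components vanish.

Let $X:\cV\to\overline C$ be the map recalled in Section 2. We summarize the structure of $V$ as follows.

\begin{proposition}\label{tangent}
There is a smooth Lipschitz map $W:C\times V/\cV\to V$, homogeneous of degree one, with $W_{(X,v)}\equiv v$ modulo $\cV$, such that the leaves are the sets $X(B)+W_{(X,v)}$. The map $\Psi(u,v)=u+W_{(X(u),v)}$, for $u$ regular, is a diffeomorphism onto $U\cap V$, and this set is dense in $V$.

If $s$ tends to $(X_0,v_0)\neq0$, with $X_0$ an interior point of the wall $\alpha=0$, then $\partial_{\zeta^\alpha}W_s\to0$. Moreover, for some $b$ the $g$-length of $\partial_{\zeta^\alpha}W_s$ at $X(b)+W_s$ is at most that of $\zeta^\alpha(b)$.
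\end{proposition}

\begin{proof}
By the preceding remark, a transversal subspace contains no nonzero constant from $\cV$. So it projects isomorphically onto $\cA/\cV=\fa\times V/\cV$. For the spaces $A_y$ the inverses are uniformly bounded. Lifting paths as before, we see that $\Sigma\to C\times V/\cV$ is a covering, hence a diffeomorphism. Writing $\iota_y=X+W_{(X,v)}$ defines $W$. It is Lipschitz by the uniform bound, and homogeneous because rays are flat paths.

The map $\Psi$ is a local diffeomorphism onto $U_0$. It is injective, because a leaf determines its center $W_s$ and then $X$. It extends to a Lipschitz map of $\cV\times V/\cV$, which is proper by \eqref{spectrum}. Hence the boundary of $U_0$ has Hausdorff codimension at least two. So $U_0$ is dense and equals $U\cap V$.

The field $\zeta^\alpha+\partial_{\zeta^\alpha}W_s$ belongs to $A_y$. Every limit of these subspaces at $(X_0,v_0)$ contains $\zeta^\alpha$, which gives the stated convergence. For the last assertion, choose $b$ with $\partial_{\zeta^\alpha}W_s\in E(b)$, and use $A_y(b)\perp E(b)$.
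\end{proof}

\section{Spaces of higher rank}

We now let $x$ vary. We have shown that $U=U'$, and that its fibers are connected. The $m$ functions $\sqrt{|\lambda_i|}$ are single valued on each fiber and horizontally constant. Since $M$ is simply connected, they are single valued on $U$. They identify all the cones $C$, and the spaces $\fa$ which they span, with one cone and one subspace of $\R^m$. A finite reflection group without nonzero fixed vectors is determined by its mirrors, so $\Gamma$ is also independent of $x$. On $\fa$ we use the $\Gamma$-average of $\sum\alpha_i^2$.

Each leaf meets each maximal integral manifold of $E_0$ in its tangent space exactly once. So the leaves have trivial holonomy in $U$, and vary smoothly with $x$. The same is then true of their affine hulls, the ellipsoids in them and their centers. Thus $\cV$ is a smooth subbundle of $TM$ with a smooth metric $G$, the manifolds $B$ form a smooth bundle, and $W$ is smooth. Let $k$ be the codimension of $\cV$.

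\begin{lemma}\label{flat}
There is a submersion $z:M\to\R^k$ with $\ker dz=\cV$ such that $dz(y)$ is constant along horizontal curves.
\end{lemma}

\begin{proof}
By Lemma \ref{isop}, $\cV$ is spanned by $E$ and the values of $\II$. By Lemma \ref{local}(2) and density, it is parallel along all geodesics. Thus $\nabla_yY\in\cV$ for every vector field $Y$ in $\cV$. Differentiating in $y$ gives $\nabla_aY\in\cV$ for all $a$. As the connection has no torsion, $\cV$ is integrable.

Take foliated coordinates $(x^a,z^\nu)$, and let $\mathcal{G}^\nu$ be the spray coefficients belonging to the $z^\nu$. We have just shown that $\partial\mathcal{G}^\nu/\partial y^a=0$. The coordinate formula for the curvature then reads $R^\nu_a=2\,\partial\mathcal{G}^\nu/\partial x^a$, and this vanishes because $E\subset\cV$. So $\mathcal{G}^\nu$ depends only on $(z,\dot z)$. Since $\cV\neq0$, it is smooth even at $\dot z=0$, and hence quadratic in $\dot z$. It defines a torsion-free linear connection on the local leaf spaces, which is flat because $E\subset\cV$. Take for $z$ the developing map.
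\end{proof}

Identifying $TM/\cV$ with $\R^k$, we obtain vector fields $W_s$, $s=(X,v)\in C\times\R^k$, with $dz(W_s)=v$. The function $s:U\to C\times\R^k$ is horizontally constant. Its level set $N_s$ meets each tangent space in one leaf. Hence $F=f(s)$ on $U$ for some function $f$. By convexity $F(W_s)\leq f(s)$, so $W_s$ is complete.

Define $\mu$ and $\mu_Z$ on $T^*M$ as before, using $p|_{\cV}$ and $G$. They are smooth on the regular covectors. The support function of the fibers of $N_s$ is $H_s=\mu_X+W_s$. We say that a regular covector $\eta$ \emph{belongs to} $b$ if $\eta|_{\cV}$ is dual to a vector of $C(b)$. Such covectors form an open subset of the annihilator of $E(b)$.

\begin{lemma}\label{ham}
If $\eta$ belongs to $b$, the Hamiltonian flow of $H_s$ moves $\eta$ by parallel transport along the $F$-geodesic with initial vector $y=X(b)+W_s$. Moreover $\{H_s,\partial_sH_s\}=0$.
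\end{lemma}

\begin{proof}
The horizontal space at $y$ is tangent to $N_s$. Choose a local section $Y$ of $N_s$ through $y$ which is horizontal at $y$. As functions on $T^*M$ we have $H_s\geq Y$, with equality at $\eta$. So their Hamiltonian vector fields agree at $\eta$. That of $Y$ is the infinitesimal parallel transport along $y$, because $Y$ is horizontal there. Since $E$ is parallel, the same argument applies at each point of the geodesic.

Let $\dot W$ and $\dot H$ be the derivatives of $W_s$ and $H_s$ in a direction $(Z,w)$. Then $\dot H(\eta)=\eta(\zeta)$, where $\zeta=Z(b)+\dot W$ is the vector of $E_0$ with $D_\zeta s=(Z,w)$. Both $E_0$ and $Ds$ are parallel along geodesics, the latter by \eqref{ricci}. So $\zeta$ is parallel, and $\dot H$ is a first integral.
\end{proof}

We use the group $\Gamma$ to separate the wind from the metric in this relation.

\begin{lemma}\label{commute}
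For all $s$ and all $Z,Z'\in\fa$, we have $\{\mu_Z,\mu_{Z'}\}=0$, $[W_s,\dot W]=0$ and $\{W_s,\mu_Z\}=0$.
\end{lemma}

\begin{proof}
Let $b$ be a local section of the bundle of the manifolds $B$. At a covector belonging to $b$, the function $\mu_Z$ agrees to first order with the linear function given by the vector field $Z(b)$. For $Z\in C$ this is the maximum property, and for other $Z$ it follows by linearity. So Lemma \ref{ham} says that
\[
[X(b)+W_s,\;Z(b)+\dot W]\in E(b).
\]
Replacing $b$ by its images under $\Gamma$, we get for every $\tau\in\Gamma$
\[
[(\tau X)(b),(\tau Z)(b)]+\Bigl([(\tau X)(b),\dot W]+[W_s,(\tau Z)(b)]\Bigr)+[W_s,\dot W]\in E(b).
\]
As functions of $\tau$, the three terms are matrix coefficients of $\Lambda^2\fa$, of $\fa$, and of the trivial representation. No two of these representations share an irreducible constituent. For irreducible $\Gamma$ this follows from Steinberg's theorem that the exterior powers of $\fa$ are irreducible and inequivalent \cite[Theorem 5.1.4]{GP}. The general case follows by splitting $\fa$ into irreducible summands $\fa_j$. Hence each of the three terms lies in $E(b)$.

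The first term gives $\{\mu_Z,\mu_{Z'}\}=0$. The third gives $[W_s,\dot W]\in\bigcap_bE(b)=0$. The second gives
\begin{equation}\label{mixed}
\{W_s,\mu_{\tau Z}\}=\{\dot W,\mu_{\tau X}\}
\end{equation}
for all $\tau$ in the linear span $\bigoplus_j\mathrm{End}\,\fa_j$ of $\Gamma$. If $\dim\fa_j\geq2$, we can arrange that $\tau X=0$ while $\tau Z$ is any vector of $\fa_j$. This proves the last assertion on $\fa_j$.

If $\fa_j=\R\zeta$, with $\zeta=\zeta^\alpha$, then \eqref{mixed} reads $\alpha(Z)\{W_s,\mu_\zeta\}=\alpha(X)\{\dot W,\mu_\zeta\}$. So the function $h=\{W_s,\mu_\zeta\}/\alpha(X)$ is independent of $s$, and $h=\{\partial_\zeta W_s,\mu_\zeta\}$. Since $r\geq2$, we may let $s$ approach a nonzero interior point of the wall $\alpha=0$ of $C\times\R^k$. By Proposition \ref{tangent}, the fields $\partial_\zeta W_s$ tend to zero pointwise and are locally uniformly bounded on $M$. So they tend to zero as distributions, and $h=0$.
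\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $r\geq2$]
If $r=n$, then $R=0$. By Akbar-Zadeh's theorem, a complete space with $R=0$ whose Cartan tensor and its vertical derivative are bounded is locally Minkowskian \cite[Section 12.4]{BCS}. So $M$ is a Minkowski space. Let now $r<n$.

The flow of $W_s$ preserves $\mu$, and hence $|\mu|^2=|p|_{\cV}|_G^2$. So it maps the fibers of $z$ isometrically onto one another, preserving $X$. Composing the flows of $k$ fields $W_s$ which project to the standard basis of $\R^k$, we identify $M$ with $M_1\times\R^k$. In this identification $G$ and $X$ are the same on all slices, and $W_s$ satisfies both conditions for a wind. The manifold $M_1$ is simply connected. It is complete, since $G$ is invariant under the isometries of $F$ and therefore comparable with $F$.

It remains to show that $M_1$ is symmetric and to identify $X$. In Lemma \ref{ham}, choose $\eta$ with $\mu(\eta)=X$. On the level set $\mu=X$, the flow of $\mu_X$ is the flow of $\frac12|\mu|^2$, which projects to the geodesics of the slices. Since $\mu_X$ and $W_s$ commute, the $F$-geodesics in $N_s$ are the curves $\exp(tW_s)\gamma_u(t)$, with $u=X(b)$.

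Let $e$ be a parallel section of $E_i$ along such a geodesic. The Jacobi fields $\phi e$, with $\phi''+\lambda_i\phi=0$, come from variations inside $N_s$ whose initial points lie in one slice. Apply $\exp(-tW_s)$ to these variations. By Lemma \ref{two}, $\exp(-tW_s)_*e$ is $G$-parallel along $\gamma_u$, and is an eigenvector of the Riemannian Jacobi operator with eigenvalue $\lambda_i$.

Write $\dot\gamma_u(t)=X(b(t))$. We have shown that $E(b(t))$ is $G$-parallel, and so is its complement $\fa(b(t))$. The commuting flows of the $\mu_Z$ show that the $Z(b(t))$ are Jacobi fields with vanishing Wronskians. They have constant inner products and span $\fa(b(t))$, so they are parallel.

The Jacobi operator of $G$ is therefore parallel along a dense set of geodesics, and $M_1$ is symmetric by Cartan's theorem. At $u=X(b)$ this operator has image $E(b)$ and kernel $\fa(b)$. In a symmetric space its image is the tangent space of the holonomy orbit. Hence $M_1$ has no Euclidean factor, the manifolds $X(B)$ are principal isotropy orbits, and $C(b)$ is a Weyl chamber. As the $Z(b(t))$ are parallel, $X$ is invariant under transvections. So it is the map of Section 3, and $F$ is a navigation metric by Proposition \ref{tangent}.
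\end{proof}

\section{Spaces of rank one}

Suppose $r=1$. On the open set where $\dim E_0=1$, the space $E$ is the tangent space of the indicatrix. By Lemma \ref{local}(1) and connectedness, the spectrum of $R_y$ is the same for all unit vectors $y$, and $0$ is a simple eigenvalue. The first of the two remaining cases is Foulon's theorem \cite{Fo}, for which we give a proof that needs no reversibility.

\begin{proposition}\label{negative}
If all the nonzero eigenvalues are negative, then $F$ is a Riemannian symmetric metric.
\end{proposition}

\begin{proof}
For $\lambda\leq0$, a bounded solution of $\varphi''+\lambda\varphi=\mathrm{const}$ is constant. So \eqref{diff} and \eqref{equal} give $P'=0$. Then \eqref{ricci} for $T=g$ gives $(Dg)'=0$. Thus the mean Cartan tensor $I=D\log\sqrt{\det g}$ satisfies $I'=0$. Applying \eqref{ricci} once more, to $T=I$, we obtain
\[
D_aI=\Theta_{R^{-1}a}\cdot I,\qquad a\in E.
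\]
This is a linear homogeneous equation for $I$ along any curve in the indicatrix. Since $I$ vanishes where $\det g$ is largest, it vanishes identically. By Deicke's theorem \cite[Section 14.4]{BCS}, $F$ is Riemannian, and Cartan's theorem applies.
\end{proof}

The other case uses the gluing argument of Allamigeon and Warner; see \cite[Chapter 5]{Be}.

\begin{proposition}\label{positive}
If some eigenvalue is positive, then after scaling (a) or (b) of Theorem \ref{main}(2) holds.
\end{proposition}

\begin{proof}
All unit speed geodesics have the same conjugate times $t_1<t_2<\cdots$, namely the positive multiples of the numbers $\pi/\sqrt\lambda$ with $\lambda>0$. Let $\Lambda$ be the indicatrix at $x$. The map $y\mapsto\exp_x(t_jy)$ has constant rank on $\Lambda$. The components of its fibers are compact and have trivial holonomy. So it factors through a fibration $\Lambda\to Q_j$ and an immersion of a closed manifold $Q_j$, with $\dim Q_j\leq n-2$.

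By the Gauss lemma, the Legendre transform of the velocity at time $t_j$ maps each fiber into a unit conormal sphere of $Q_j$. This map is an injective immersion between closed connected manifolds of equal dimension. So it identifies $\Lambda$ with the unit conormal bundle of $Q_j$. The same holds for $t_0=0$ and $Q_0=\{x\}$.

Consider the double mapping cylinder of $Q_j\leftarrow\Lambda\to Q_{j+1}$. The exponential map on $\Lambda\times[t_j,t_{j+1}]$ induces a map from it to $M$. This is a local homeomorphism: in the interior because there are no conjugate times, and at the ends by the tubular neighborhood theorem \cite{AJ} for $F$ and its reverse. As $M$ is simply connected, it is a homeomorphism. With coefficients in $\mathbb{Z}_2$, the cases $j=0,1$ give
\[
H_i(Q_1)\cong H_i(M)\cong H_i(Q_1)\oplus H_i(Q_2),\qquad 0<i<n-1 .
\]
So $Q_2$ is a point. Every nonzero eigenvalue is therefore positive, with $t_2\sqrt\lambda\in\pi\mathbb{Z}$. Since $t_2\leq2t_1$, we get $t_2=2t_1$. The only possible nonzero eigenvalues are $\lambda_{\max}$ and $\lambda_{\max}/4$.

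The case $j=0$ shows that $M$ is the mapping cone of $\Lambda\to Q_1$. If only $\lambda_{\max}$ occurs, $Q_1$ is a point and we have (a). Otherwise let $d<n-1$ be the multiplicity of $\lambda_{\max}$. The geodesic flow at time $t_1$ permutes the integral manifolds of the top eigenspace in the indicatrices of $M$. So the Legendre image of each of them is a unit conormal sphere. Thus $\Lambda\to Q_1$ is equivalent to a smooth fibration of $S^{n-1}$ by great $d$-spheres.

Such a fibration exists only if $d\in\{1,3,7\}$ and $d+1$ divides $n$, with $n=16$ when $d=7$; see \cite{GWY}. By the Gysin sequence and the Thom isomorphism, $H^*(M;\mathbb{Z})$ is a truncated polynomial ring on a generator of degree $d+1$. Finally, the fibration is topologically equivalent to a Hopf fibration when $d=1$ by \cite{Mc}, and when $(d,n)=(3,8)$ or $(7,16)$ by \cite{GWY}. Its mapping cone is then the projective space. This gives (b).
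\end{proof}

A space of rank at least two has flags of zero curvature. So Section 6, together with Propositions \ref{negative} and \ref{positive}, completes the proof of Theorem \ref{main}.

\section{Appendix: transversal subspaces}

Here we prove Lemma \ref{onto}, in the notation of Section \ref{fiber}.

Suppose $A+V\neq\cA$. Then some linear combination of the $\alpha_i$ vanishes on $A$ but not on $\cA$. The linear relations among the $\alpha_i|_A$ are spanned by those of minimal support. So we may take this combination to have a minimal support $I$. Choose $\zeta_0\in\cA$ on which the combination and all the $\alpha_j$ are nonzero.

Let $A_I\subset A$ be the common kernel of the $\alpha_i$, $i\in I$, and let $J\supset I$ be the set of all $j$ with $\alpha_j|_{A_I}=0$. The space $A'=A/A_I$ has dimension $|I|-1$. The affine hyperplanes $\alpha_i(\zeta_0+\zeta)=0$, $i\in I$, bound a simplex in $A'$. Hence the hyperplanes with $i\in J$ cut out a bounded open cell $\Delta$. If $|I|=1$, we take $\Delta=A'=\{0\}$.

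Choose $\zeta_1\in A_I$ with $\alpha_j(\zeta_1)\neq0$ for all $j\notin J$, and let $L$ be a component of a fiber of $\zeta_1$. It is a compact manifold of positive dimension, tangent to $\bigoplus_{j\in J}E_j$. The spaces $T=\bigoplus_{j\notin J}E_j(b)$ and $A_I(b)$ are constant along $L$. Consider
\[
\Phi:L\times A'\to V'=V/(T\oplus A_I(b)),\qquad\Phi(b,\zeta)=\zeta_0(b)+\zeta(b).
\]
Since $A$ is transversal, $\Phi$ is a local diffeomorphism on $L\times\Delta$. So $\Phi(L\times\Delta)$ is a nonempty bounded open set, whose boundary lies in $\Phi(L\times\partial\Delta)$. On the product of $L$ with an open face of $\partial\Delta$, the map $\Phi$ has constant rank at most $\dim V'-2$: one dimension is lost in $A'$, and some $E_j$ is annihilated. Thus the boundary lies in a countable union of submanifolds of codimension at least two. Such a set cannot separate $V'$. This contradiction proves the lemma.

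\end{document}
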